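\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[]{Non-existence of multivortex minimizers for the Ginzburg-Landau energy just above critical coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the magnetic Ginzburg-Landau energy on the plane, i.e. the abelian Higgs model, with coupling constant $\la>1$. According to a conjecture of Jaffe and Taubes, the energy has no minimizer of degree $n$ when $|n|\geq2$. This is known for large $\la$. We prove it for $1<\la\leq\la_0$, where $\la_0$ does not depend on the degree, and we show that the infimum equals $|n|$ times the energy of one vortex. The proof rests on a sharp gradient bound for self-dual vortices. This bound also shows that the potential energy of every self-dual multivortex exceeds that of the same number of infinitely separated vortices.
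\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the question of whether the vortices of a type II superconductor can bind. The accepted answer is that they cannot: the cheapest way to carry $n$ quanta of magnetic flux should be to use $n$ single vortices and to send them infinitely far apart.

We first recall the physical context. In the Ginzburg-Landau theory two vortices repel through the magnetic field and attract through the modulus of the order parameter. The balance depends on a coupling constant $\la$, and at the critical value $\la=1$ the two effects cancel at all distances \cite{Bo,Ta}. For $\la>1$ the repulsion prevails at large distances \cite{Sp,GS2}, and numerical computations indicate that two vortices repel at every distance \cite{JR}. These facts do not exclude a bound state made of many overlapping vortices. The usual identification of the lower critical field with the energy per unit flux of a single vortex takes for granted that there is no such state.

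Let us define the model. A \emph{configuration} is a pair $u\in H^1_{loc}(\R^2;\mathbb C)$, $A\in H^1_{loc}(\R^2;\R^2)$. We write $\nabla_A=(\nabla_1,\nabla_2)=\nabla-iA$ and
\[
\rho=|u|,\qquad w=\frac{1-\rho^2}2,\qquad B=\curl A,\qquad J=\im\big(\overline{\nabla_1u}\,\nabla_2u\big).
\]
These quantities are invariant under the gauge transformations $(u,A)\mapsto(e^{i\gamma}u,A+\nabla\gamma)$, and so is the energy
\[
E_\la[u,A]=\frac12\int\big(|\nabla_Au|^2+B^2+\la w^2\big).
\]
A configuration of finite energy has an integer \emph{degree} $n=\frac1\pi\int(J+wB)$. For rapidly decaying fields it is the winding number of $u$ at infinity, and $\int B=2\pi n$. We denote by $I_n(\la)$ the infimum of $E_\la$ in degree $n$. Critical points of the energy solve
\begin{equation}\label{GL}
-\nabla_A\cdot\nabla_Au=\la wu,\qquad(\partial_2B,-\partial_1B)=\im(\bar u\,\nabla_Au).
\end{equation}
By the \emph{radial vortex} we mean a minimizer of $E_\la$ among the configurations of degree one of the form $u=f_\la(r)e^{i\theta}$, $A=a_\la(r)\nabla\theta$. It exists and is a smooth solution of \eqref{GL}, and $f_\la$, $a_\la$ increase from $0$ to $1$ (see \cite{Pl,BC,GS1}). Its energy is denoted by $\EE(\la)$.

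Jaffe and Taubes \cite{JT} conjectured that for $\la>1$ the infimum $I_n(\la)$ is not attained if $|n|\geq2$. Rivi\`ere \cite{Ri} proved this in the strongly repulsive limit, that is for large $\la$. Gustafson and Sigal \cite{GS1} showed that the symmetric solutions of degree $|n|\geq2$ are unstable for all $\la>1$, which leaves open the possibility of minimizers without symmetry. Our main result settles the conjecture, for all degrees at once, in the regime where the repulsion is weakest.

\begin{teo}[Infimum of the energy above critical coupling]\label{main}
There exists $\la_0>1$ such that for every $\la\in(1,\la_0]$ and every $n\in\mathbb Z$
\[
I_n(\la)=|n|\,\EE(\la).
\]
If $|n|\geq2$ the infimum is not attained. If $n=1$ it is attained only by the radial vortex, up to translations and gauge transformations.
\end{teo}

In particular, for these values of $\la$ the least energy per unit flux is $\EE(\la)/2\pi$. Some remarks on the strategy are in order. At $\la=1$ both $I_n$ and $n\EE$ equal $\pi n$. By scaling, the derivative in $\la$ of a minimal energy is proportional to the magnetic energy $\int B^2$ of the minimizer. So we have to prove that a minimizer has more magnetic energy than $n$ radial vortices. There are two difficulties. One needs this inequality for all the minimizers at $\la=1$, which are not explicit. Moreover, the inequality degenerates when the vortices separate, so that it does not extend to $\la>1$ by continuity.

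In Section 2 we collect the basic identities and bounds for the model.

In Section 3 we treat the case $\la=1$. Here the minimizers are the \emph{self-dual} configurations, defined by
\begin{equation}\label{sd}
(\nabla_1+i\nabla_2)u=0,\qquad B=w .
\end{equation}
By Taubes' theorem \cite{Ta}, those of degree $n$ are parametrized up to gauge by the $n$ zeros of $u$, which are arbitrary. We write $f=f_1$, and we prove that at each level of $|u|$ the single vortex is the steepest of all self-dual configurations.

\begin{teo}[Gradient bound for self-dual vortices]\label{grad}
Let $(u,A)$ be a smooth solution of \eqref{sd} on $\R^2$ with $|u|<1$, possibly of infinite energy. Then the function $s=f^{-1}(|u|)$ satisfies $|\nabla s|\leq1$, and equality holds on an open set only for a translate of the radial vortex. Moreover, if the energy is finite and the degree is $n\geq2$, then
\begin{equation}\label{pot}
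\int_{\R^2}(1-|u|^2)^2>n\int_{\R^2}\big(1-f(|x|)^2\big)^2 .
\end{equation}
\end{teo}

The left-hand side of \eqref{pot} is the potential which drives the motion of vortices near critical coupling \cite{St}. For $n=2$ it was studied numerically in \cite{Sh}. Our proof belongs to the family of gradient estimates by the maximum principle, such as Modica's \cite{Mo}. The device of writing a solution as a function of the radius of a model solution is used, for other equations, in \cite{ABM}.

In Section 4 we compare an arbitrary solution of \eqref{GL} with a superposition of radial vortices, with an error which does not depend on their number. In Section 5 we deduce the lower bound on the magnetic energy. Vortices which are close to each other are handled by Theorem \ref{grad}. Two vortices at a large distance $d$ gain an amount of order $d^{1/2}e^{-d}$ from the region between them, and this exceeds the error at their cores. In Section 6 we prove Theorem \ref{main}. Appendix A contains the estimates on the radial vortex, and Appendix B an estimate on the overlap of two tails.

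We stress that the conjecture is not proved here for every $\la>1$. The number $\la_0$ comes from compactness arguments and is not explicit, and the couplings between $\la_0$ and the range of \cite{Ri} are not covered. To reach them by the present method one would need a substitute for Theorem \ref{grad} valid for the second order system \eqref{GL}.

\section{Basic properties of the model}
In this section we record the identities and the a priori bounds used later. From now on $1\leq\la\leq2$.

Besides the plane we consider square tori of side at least $2$, on which $u$ is a section of a line bundle of degree $n$ and $\int B=2\pi n$. We identify a configuration on a torus with its lift to $\R^2$. Integrals without a specified domain, measures and cardinalities then refer to one period cell. The disc of center $x$ and radius $r$ is denoted by $D_r(x)$.

Put $\sigma=(\nabla_1+i\nabla_2)u$ and $\chi=w-B$. Since $|\sigma|^2=|\nabla_Au|^2-2J$, we have Bogomolny's identity
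\begin{equation}\label{bog}
E_\la=\pi n+\int q,\qquad q=\tfrac12\big(|\sigma|^2+\chi^2+(\la-1)w^2\big).
\end{equation}
For a solution of \eqref{GL} a direct computation gives
\begin{gather}
\Delta w=\la\rho^2w-|\nabla_Au|^2,\qquad\Delta B=\rho^2B-2J,\label{id1}\\
\rho^2|\nabla_Au|^2=|\nabla w|^2+|\nabla B|^2,\qquad\rho^2J=\nabla w\cdot\nabla B,\label{id2}\\
(-\Delta+\rho^2)\chi=|\sigma|^2-(\la-1)\rho^2w,\qquad(\partial_1+i\partial_2)\chi=-\bar u\sigma .\label{id3}
\end{gather}
Where $u\neq0$, equations \eqref{id1} and \eqref{id2} form a closed system for $(w,B)$. There we also have
\begin{equation}\label{id4}
\dive(\rho^{-2}\nabla B)=B,\qquad\nabla\arg u=A+\rho^{-2}(\partial_2B,-\partial_1B).
\end{equation}
In particular, a solution on $\R^2$ with isolated zeros is determined up to gauge by $(w,B)$.

We call \emph{admissible} a smooth solution of \eqref{GL} with $u\not\equiv0$, which either lives on a torus or has finite energy on the plane. In the second case $w$, $B$ and $\nabla_Au$ decay exponentially \cite[Chapter III]{JT}.

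\begin{lem}\label{compact}
An admissible solution satisfies $\rho\leq1$ and $|B|\leq w+\frac{\la-1}2$, and each derivative of $w$ and $B$ is bounded by a universal constant. Any sequence of admissible solutions has a subsequence converging in $C^\infty_{loc}(\R^2)$ after gauge transformations. If the couplings tend to $1$, the limit has the following properties.

{\rm(i)} If $\chi$ vanishes at one point, then the limit is self-dual.

{\rm(ii)} If $\rho\geq1/2$ everywhere, then $w=B=0$.
\end{lem}
\begin{proof}
By \eqref{id1} and the maximum principle, $w\geq0$. The functions $v_\pm=w\pm B+\frac{\la-1}2$ satisfy
\[
(-\Delta+\rho^2)v_\pm=|\nabla_Au|^2\pm2J+(\la-1)\rho^2\big(\tfrac12-w\big)\geq0,
\]
so they are nonnegative too. Since $u$ and $B$ are bounded, elliptic estimates in the Coulomb gauge on discs give the bounds on derivatives and the compactness.

If $\la\to1$, the limit satisfies $\chi\geq0$ and $(-\Delta+\rho^2)\chi=|\sigma|^2$. Hence (i) follows from the strong maximum principle. For (ii), after passing to a further limit of translates the supremum of $|B|$ is attained, and it is zero by \eqref{id4}. Then $\Delta\rho=-w\rho\leq0$. A bounded superharmonic function on the plane is constant, so $w=0$.
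\end{proof}

We shall also need to close up a configuration outside a disc.

\begin{lem}\label{cap}
Suppose that on a circle $S$ of radius $r\geq1$ the function $u$ is of class $H^1$, satisfies $\rho\geq1/2$ and has winding number $n$. Then there is a configuration of degree $n$ which agrees with $(u,A)$ inside $S$ up to gauge, has zero energy density outside the concentric circle of radius $r+1$, and has energy at most $C\int_S(|\nabla_Au|^2+w^2)$ outside $S$.
\end{lem}
\begin{proof}
On $S$ write $u=\rho(\theta)e^{i\vartheta(\theta)}$ and $d\vartheta-A=j(\theta)d\theta$. Let $\zeta$ be the radial function which decreases linearly from $1$ to $0$ between the radii $r$ and $r+1$, and vanishes afterwards. Outside $S$ put
\[
\tilde u=\big(1-\zeta(1-\rho(\theta))\big)e^{i\vartheta(\theta)},\qquad\tilde A=d\vartheta-\zeta j(\theta)d\theta .
\]
The estimate follows by inspection. The tangential component of the connection is continuous across $S$, so a change to the Coulomb gauge on a larger disc restores the $H^1_{loc}$ regularity.
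\end{proof}

If the energy is finite, there are circles of diverging radii on which $\int_S(|\nabla_Au|^2+w^2)\to0$, and on them $\rho\to1$ uniformly. Thus every configuration is approximated in energy by configurations of the same degree whose energy density has compact support. Placing several of these side by side we get
\begin{equation}\label{upper}
I_n(\la)\leq n\,\EE(\la),\qquad n\geq1 .
\end{equation}

\section{Variational Analysis: the self-dual case}
In this section we prove Theorem \ref{grad}. First we establish a monotonicity property of the radial profile. Then we derive a differential inequality for $|\nabla s|^2$. Finally we convert the gradient bound into \eqref{pot} by means of a local density, which will be used again in Section 5.

Put $W=(1-f^2)/2$ and $h=1-a_1$. For the radial vortex, equations \eqref{sd} read $f'=fh/r$ and $h'=-rW$. Therefore the function $b=rW/h$ satisfies
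\begin{equation}\label{beq}
f'=\frac{fW}b,\qquad b'=\frac br+b^2-f^2,\qquad b(0)=0,\quad b'(0)=\frac12 .
\end{equation}
We recall that $f'(0)>0$.

\begin{lem}\label{bmon}
One has $b'>0$, and $b(r)\to1$ as $r\to\infty$.
\end{lem}
\begin{proof}
At a zero of $b'$ we have $b''=-b/r^2-2ff'<0$. So if $b'$ vanished, $b$ would be decreasing from that point on. By \eqref{beq} its limit would be $1$. But then $b>1>f$ and $b'>0$, which is a contradiction. Hence $b$ is increasing. Since $b'\geq b^2-1$ and $b$ does not blow up, we have $b\leq1$. The limit is $1$, again by \eqref{beq}.
\end{proof}

\begin{proof}[Proof of the gradient bound in Theorem \ref{grad}]
We may assume $u\not\equiv0$. Self-dual configurations solve \eqref{GL} with $\la=1$. By \eqref{id2} and \eqref{id4} we have $|\nabla\rho|^2=J$ and $\Delta\log\rho=-w$ where $u\neq0$. Thus
\[
P=J/f'(s)^2
\]
is continuous on $\R^2$ and equals $|\nabla s|^2$ away from the zeros of $u$.

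We first show that $P\leq1$ at a zero $z$. The positive part of $\log\rho-\log f(|x-z|)$ is bounded, is subharmonic away from $z$, and tends to zero at infinity. Hence it vanishes, that is $\rho\leq f(|x-z|)$. The differential of $u$ at $z$ is complex linear, so $\rho=\sqrt{J(z)}\,|x-z|+o(|x-z|)$. This gives $P(z)\leq1$.

Away from the zeros, the equation for $\log\rho=\log f(s)$ becomes
\begin{equation}\label{seq}
\Delta s=\Big(b+\frac1s\Big)P-b,\qquad b=b(s).
\end{equation}
In two dimensions, wherever $\nabla s\neq0$ one has the identity
\[
\Delta\log|\nabla s|=\dive\Big(\frac{\Delta s}{|\nabla s|^2}\nabla s\Big).
\]
Inserting \eqref{seq}, we find that $v=\log P$ satisfies
\[
\frac12\Delta v-\frac bP\nabla s\cdot\nabla v=\Big(b'+\frac{2b}s\Big)(P-1)+b^2\frac{(P-1)^2}P .
\]
By Lemma \ref{bmon}, $c_0=\inf(b'+2b/s+b^2)$ is positive. Moreover $(P-1)^2/P\geq v^2$. On the open set $\{P>1\}$, which contains no zero of $u$, we obtain
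\begin{equation}\label{KO}
\tfrac12\Delta v+|\nabla v|\geq c_0v^2 .
\end{equation}
We conclude by the argument of Keller and Osserman (see \cite{Os}). Let $\eta=(1-|x|^2/\ell^2)^2$ with $\ell\geq1$. At a positive maximum of $\eta v$ in $D_\ell(0)$ we have $\eta|\nabla v|\leq Cv/\ell$ and $\eta\Delta v\leq Cv/\ell^2$. Then \eqref{KO} gives $\eta v\leq C/\ell$. Letting $\ell\to\infty$ we get $P\leq1$.

Suppose that $P=1$ on an open set, which we may take free of zeros. There $\Delta s=1/s$ and $\nabla^2s\,\nabla s=0$, so the Hessian of $s^2/2$ is the identity. Hence $s=|x-z|$ locally, for some $z$. Solutions are analytic in the Coulomb gauge, so $\rho=f(|x-z|)$ on the whole plane.
\end{proof}

Now we introduce the local density. Define $m:[0,1/2]\to\R$ by $m(0)=0$ and
\[
m(W(r))=\frac1{h(r)}\int_r^\infty W(t)^2\,t\,dt,\qquad\beta:=m\big(\tfrac12\big)=\frac1{2\pi}\int_{\R^2}W^2 .
\]
Since $h(r)=\int_r^\infty W(t)\,t\,dt$, we have $0<m(W)<W$. Differentiation gives
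\begin{equation}\label{meq}
m'(W)\,f'^2=W\big(W-m(W)\big).
\end{equation}
By \eqref{beq}, $0<m'(W)\leq b^2/f^2$, so $m'$ is bounded. Furthermore $m$ is smooth on $(0,1/2]$, because $W$ and $m(W)$ are smooth functions of $r^2$ and $f'(0)>0$. Hence
\[
\kappa(t)=\frac{\beta-m(t)}{1-2t}
\]
is Lipschitz on $[0,1/2]$.

Let $w_\la$ and $B_\la$ be the fields of the radial vortex, and let $\beta_\la=\frac1{2\pi}\int B_\la^2$, so that $\beta_1=\beta$. For any solution of \eqref{GL} with $\rho\leq1$ we put
\begin{equation}\label{G}
G=B^2-\beta_\la B+\frac{\beta_\la}\beta\dive\big(\kappa(w)\nabla B\big)=B^2-\frac{\beta_\la}\beta\big(m(w)B+m'(w)J\big).
\end{equation}
The second equality follows from \eqref{id1} and \eqref{id2}. Notice that $J=0$ where $w=0$. For an admissible solution of degree $n$,
\begin{equation}\label{intG}
\int G=\int B^2-n\int_{\R^2}B_\la^2 .
\end{equation}

\begin{proof}[Proof of \eqref{pot}]
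For a self-dual configuration, \eqref{G} and \eqref{meq} give
\begin{equation}\label{Gsd}
G=w\big(w-m(w)\big)(1-P)\geq0 .
\end{equation}
By the first part of the theorem, $G\not\equiv0$ if $n\geq2$. Since $B=w$, the claim follows from \eqref{intG}.
\end{proof}

\section{Solutions near critical coupling}
In this section we separate the isolated vortices of an admissible solution from the rest. We then estimate the difference between the solution and the superposition of its isolated vortices.

Let $\varphi(r)=(1+r)^{-1/2}e^{-r}$. By Lemma \ref{radial}, the radial vortex converges to the self-dual one as $\la\to1$, and for $\la$ close to $1$
\begin{equation}\label{tails}
w_\la+|\nabla w_\la|+B_\la+|\nabla B_\la|\leq C\varphi,\qquad B_\la\geq c\varphi .
\end{equation}
We do not assume that the radial vortex is unique. All the constants below are independent of which one is chosen, of the admissible solution, of its degree and of the torus.

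Fix $r_0\geq1$ with $f(r_0)>3/4$, and let $R$ be large. A zero $z$ of $u$ is called \emph{good} if
\[
|w(x)-W(|x-z|)|+|B(x)-W(|x-z|)|\leq1/R\qquad\text{on }D_R(z).
\]
By Lemma \ref{compact} and interpolation, $w$ and $B$ are then $C^2$-close to $W$ near $z$. So for $R$ large $z$ is the only zero of $u$ in $D_R(z)$. It has index one, since $2J(z)=-\Delta B(z)>0$.

Let $Z$ be the set of good zeros. Let $Y$ be a maximal $1$-separated subset of
\[
\{x:\ \rho(x)\leq1/2,\ \dist(x,Z)>r_0\},
\]
chosen periodic in the case of a torus. Thus $\rho>1/2$ at distance larger than $r_0$ from $Z\cup Y$. For $z\in Z$ we denote by $w_z$, $B_z$, $G_z$ the quantities attached to the radial vortex centered at $z$, and we put $\varphi_z=\varphi(|\cdot-z|)$. We define
\[
\Phi=\sum_{z\in Z}\varphi_z,\qquad\Pi=\sum_{z\neq z'}\varphi_z\varphi_{z'},\qquad M=e^{-|\cdot|/2}*\Pi+\sum_{y\in Y}e^{-|\cdot-y|/2},
\]
where the sums run over the lifted sets. These functions are bounded uniformly in $R$, and
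\begin{equation}\label{harn}
\Pi\leq CM,\qquad M(x')\leq e^{|x-x'|/2}M(x).
\end{equation}
The total amount of interaction is measured by
\[
\II=\#Y+\int\Pi,\qquad\text{so that}\qquad\int M\leq C\,\II .
\]

\begin{lem}\label{approx}
There exist $R_0$, $\la_1>1$ and $C$ such that, for $R\geq R_0$ and $\la\leq\la_1$, every admissible solution satisfies
\[
|V|+|\nabla V|\leq CM,\qquad\text{where }V=\Big(w-\sum_zw_z,\ B-\sum_zB_z\Big).
\]
\end{lem}
\begin{proof}
We shall use the following Liouville property. If $|v|\leq Ce^{|x|/2}$, and either $\Delta v=v$ or $\Delta v=f^2v$ on $\R^2$, then $v=0$. Indeed, compare $v$ outside a large disc with a constant plus a small multiple of the Bessel function $I_0(3|x|/4)$. One finds that $|v|$ attains its maximum, and the maximum principle applies.

It is enough to prove the estimate with $M+\delta$ in place of $M$, for all $\delta>0$. Suppose that it fails. Then there are solutions with $R_k\to\infty$ and $\la_k\to1$, and numbers $\delta_k>0$, such that
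\[
\Lambda_k=\sup\frac{|V_k|+|\nabla V_k|}{M_k+\delta_k}\to\infty .
\]
Choose $x_k$ where the quotient exceeds $\Lambda_k/2$, and put $t_k=\Lambda_k(M_k(x_k)+\delta_k)$. By \eqref{harn},
\begin{equation}\label{norm}
|V_k|+|\nabla V_k|\leq t_ke^{|x-x_k|/2},\qquad\big(|V_k|+|\nabla V_k|\big)(x_k)\geq t_k/2,
\end{equation}
and $\Pi_k=o(t_k)$ at bounded distance from $x_k$. The sequence $t_k$ is bounded, so $M_k(x_k)\to0$ and $\dist(x_k,Y_k)\to\infty$. We show that a subsequence of $V_k/t_k$ tends to zero in $C^1$ near $x_k$, which contradicts \eqref{norm}.

\emph{Case 1: $\dist(x_k,Z_k)\to\infty$.} Translate $x_k$ to the origin. By Lemma \ref{compact}(ii), $(w_k,B_k)\to0$ in $C^1_{loc}$. Write \eqref{id1}--\eqref{id2} as $\Delta(w,B)=N_\la(w,B,\nabla w,\nabla B)$, where $N_\la$ is smooth near $0$ and $N_\la(0)=0$. For small vectors $p_i$ one has
\[
\Big|N_\la\Big(\sum p_i\Big)-\sum N_\la(p_i)\Big|\leq C\sum_{i\neq j}|p_i||p_j| .
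\]
So the superposition solves the system up to an error $O(\Pi_k)=o(t_k)$. Therefore a subsequence of $V_k/t_k$ converges in $C^1_{loc}$ to a solution of $\Delta V=V$. The limit vanishes by the Liouville property.

\emph{Case 2: a good zero stays at bounded distance from $x_k$.} Translate this zero to the origin. On bounded sets the other good zeros contribute $O(\Pi_k)=o(t_k)$ to $V_k$. So we may replace $V_k$ by $(w_k-w_{\la_k},B_k-B_{\la_k})$.

We use the gauge in which
\[
A_k(x)=(-x_2,x_1)\int_0^1B_k(tx)\,t\,dt,\qquad u_k(1,0)>0 .
\]
The radial vortex is already in this gauge, and $(u_k,A_k)$ converges to the self-dual radial vortex $(U,\mathcal A)$. Let $(\xi_k,\alpha_k)$ be the difference between $(u_k,A_k)$ and the radial vortex with coupling $\la_k$. Then $\xi_k(0)=0$, and $\alpha_k=O(t_k)$ in $C^1_{loc}$. By the second formula in \eqref{id4}, $\xi_k=O(t_k)$ in $C^1_{loc}(\R^2\setminus\{0\})$. Subtracting the equations, we get locally
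\[
|\Delta\xi_k|\leq C(|\xi_k|+|\nabla\xi_k|+t_k).
\]
Let $\zeta$ be a cutoff supported in $D_\ve(0)$ and equal to $1$ near $0$. Then
\[
\|\Delta(\zeta\xi_k)\|_4\leq C\ve\|\Delta(\zeta\xi_k)\|_4+C_\ve t_k .
\]
Taking $\ve$ small, we find $\xi_k=O(t_k)$ in $W^{2,4}_{loc}(\R^2)$. Along a subsequence, $\xi_k/t_k\to\xi$ in $C^1_{loc}$ and $\alpha_k/t_k\to\alpha$ locally uniformly. By the second equation in \eqref{GL}, $V_k/t_k$ converges in $C^1_{loc}$ to
\[
(\dot w,\dot B)=\big(-\re(\bar U\xi),\ \curl\alpha\big).
\]

Now subtract the identities \eqref{id3} for the two solutions and divide by $t_k$. Since $\sigma$, $\chi$ and $\la_k-1$ tend to zero for both, the function $\dot\chi=\dot w-\dot B$ satisfies
\[
\Delta\dot\chi=f^2\dot\chi,\qquad(\partial_1+i\partial_2)\dot\chi=-\bar U\big[(\nabla_1+i\nabla_2)\xi-i(\alpha_1+i\alpha_2)U\big],
\]
where the covariant derivatives refer to $\mathcal A$. By the Liouville property, $\dot\chi=0$. The function $\psi=\xi/U$ is locally bounded because $\xi(0)=0$. It satisfies $(\partial_1+i\partial_2)\psi=i(\alpha_1+i\alpha_2)$ away from the origin, hence in the sense of distributions on $\R^2$. Applying $\partial_1-i\partial_2$ and taking real parts, we obtain
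\[
\Delta\re\psi=-\dot B=-\dot w=f^2\re\psi .
\]
The Liouville property gives $\re\psi=0$, so $\dot w=\dot B=0$.
\end{proof}

If $\II=0$, then $M=0$ and $Z$ has at most one point. So Lemma \ref{approx} shows that a solution of positive degree with $\II=0$ is the radial vortex on the plane, up to translation and gauge.

\section{The magnetic energy}
The aim of this section is the following lower bound.

\begin{prop}\label{mag}
There exist $\la_0>1$ and $c>0$ with the following property. Let $1\leq\la\leq\la_0$, and let $(u,A)$ be an admissible solution of degree $n\geq1$ with $E_\la[u,A]\leq n\EE(\la)$. If $n\geq2$, assume also that $I_1(\la)=\EE(\la)$. Then
\[
\int B^2\geq n\int_{\R^2}B_\la^2+c\,\II .
\]
\end{prop}

Since $\int_{\R^2}G_z=0$, by \eqref{intG} we have to bound from below the integral of $\widetilde G=G-\sum_zG_z$. We split it by means of the weight
\[
\omega(x)=\min\big\{1,\ e^{(\dist(x,Y)-L)/R}\big\},
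\]
where $L>0$, and $\omega=1$ if $Y$ is empty. Notice that $|\nabla\omega|\leq\omega/R$. Lemma \ref{far} treats $\int\omega\widetilde G$. Lemma \ref{near} treats the remaining part outside the set
\[
N_\tau=\{|\chi|\geq\tau\},
\]
on which the solution is far from being self-dual. Lemma \ref{defect} shows that this set is negligible.

\begin{lem}\label{far}
There exist $R\geq R_0$ and $c,C>0$ such that for $\la\leq\la_1$ and every $L>0$
\[
\int\omega\widetilde G\geq c\int\omega\Pi-Ce^{-L/R}\,\#Y .
\]
\end{lem}
\begin{proof}
We take $R\geq4$, and in this proof the constants do not depend on $R$ or $L$. Put $\mathcal Y=e^{-L/R}\#Y=\sum_y\omega(y)$. Since $\omega(x)\leq e^{|x-x'|/4}\omega(x')$, the definition of $M$ gives
\begin{equation}\label{wM}
\int\omega M\leq C\int\omega\Pi+C\mathcal Y,\qquad\int\omega\Phi M\leq C\int\omega\Pi\,e^{-\dist(\cdot,Z)/8}+C\mathcal Y .
\end{equation}
We estimate the three terms in the first expression \eqref{G}. By \eqref{tails} and Lemma \ref{approx},
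\[
B^2-\sum_zB_z^2\geq c\,\Pi-C\Phi M .
\]
If $g$ is bounded and Lipschitz, then
\begin{equation}\label{lip}
\Big|g(w)\nabla B-\sum_zg(w_z)\nabla B_z\Big|\leq CM+C\sum_z|w-w_z|\varphi_z\leq CM .
\end{equation}
Taking $g=\kappa$ and integrating by parts, we see that the divergence term contributes at most $CR^{-1}\int\omega M$ in absolute value.

For the linear term, let $\zeta$ be a Lipschitz cutoff which vanishes within distance $r_0$ of $Z\cup Y$ and equals $1$ beyond distance $r_0+1$. On its support we have $\rho\geq1/2$, and the same holds for each radial vortex if $\la_1$ is close to $1$. There we use $B=\dive(\rho^{-2}\nabla B)$ and the same identity for $B_z$. We integrate by parts against $\omega\zeta$ and apply \eqref{lip} with $g(t)=(1-2t)^{-1}$. Where $\zeta<1$, either $\Phi\geq c$ or a point of $Y$ is at bounded distance. Thus
\[
\Big|\int\omega\Big(B-\sum_zB_z\Big)\Big|\leq\frac CR\int\omega M+C\int\omega\Phi M+C\mathcal Y .
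\]
Together with \eqref{wM}, these estimates give
\begin{equation}\label{far1}
\int\omega\widetilde G\geq\Big(c-\frac CR\Big)\int\omega\Pi-C\int\omega\Pi\,e^{-\dist(\cdot,Z)/8}-C\mathcal Y .
\end{equation}

It remains to show that $\Pi$ is mostly located away from the cores. Let $\Psi_z=\sum_{z'\neq z}\varphi(|z-z'|)$. On $D_K(z)$ we have $\Pi\leq\Phi^2-\varphi_z^2\leq C_K\Psi_z$. On the other hand, good zeros are at mutual distance at least $R$, and Lemma \ref{corridor} with $\ell=R/2$ gives
\[
\int\omega\Pi\geq cR\sum_z\omega(z)\Psi_z .
\]
Therefore
\[
\int\omega\Pi\,e^{-\dist(\cdot,Z)/8}\leq\Big(e^{-K/8}+\frac{C_K}R\Big)\int\omega\Pi .
\]
We insert this in \eqref{far1}, and choose first $K$ and then $R$ large.
\end{proof}

From now on $R$ is fixed.

\begin{lem}\label{near}
There exists $c_*>0$ such that, for every $\ve>0$, the following statements hold when $\tau$ and $\la-1$ are small enough.

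{\rm(a)} $G\geq-\ve$ outside $N_\tau$, and $\sum_z|G_z|\leq\ve$ everywhere.

{\rm(b)} If $y\in Y$ and $D_{1/2}(y)\not\subset N_\tau$, then $\int_{D_{1/2}(y)}G\geq c_*$.
\end{lem}
\begin{proof}
Take solutions with $\la_k\to1$ and points $x_k$ with $\chi_k(x_k)\to0$. By Lemma \ref{compact}(i), a subsequence centered at $x_k$ converges to a self-dual configuration. The densities $G_k$ converge locally uniformly, and the limit is nonnegative by \eqref{Gsd}. This proves the first claim in (a). The density of the radial vortex is bounded by $C\varphi^2$ and tends to zero as $\la\to1$, which proves the second.

Suppose that no constant $c_*$ works in (b). Centering at points $y_k\in Y_k$, we obtain a self-dual limit with $\rho(0)\leq1/2$ and $G=0$ on $D_{1/2}(0)$. By the strong maximum principle $w>0$, so $P=1$ on that disc. By Theorem \ref{grad} the limit is a radial vortex, and its center $z$ satisfies $|z|<r_0$. Then $u_k$ has a zero $z_k\to z$, which is good for large $k$. This contradicts $\dist(y_k,Z_k)>r_0$.
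\end{proof}

\begin{lem}\label{defect}
Let $\tau,\ve>0$. If $\la-1$ is small enough, every solution as in Proposition \ref{mag} satisfies $|N_\tau|\leq\ve\,\II$.
\end{lem}
\begin{proof}
Put $e_\la=\EE(\la)-\pi$, which tends to zero as $\la\to1$. By \eqref{bog},
\begin{equation}\label{budget}
\int q\leq ne_\la .
\end{equation}
If $n=1$, this and the bound on $\nabla\chi$ show that $N_\tau$ is empty. So let $n\geq2$, in which case $\II>0$. The idea is that the well isolated vortices use up almost all the right-hand side of \eqref{budget}.

For $z\in Z$ let $d_z$ be the distance from $z$ to the rest of $Z\cup Y$. Fix $K\geq1$ and a number $D$ much larger than $K$. We call $z$ \emph{remote} if $d_z\geq D$. At most $C_D\II$ good zeros are not remote. Moreover, integrating the estimate of Lemma \ref{approx} gives $n\leq\#Z+C\II$. Hence the number $n'$ of remote zeros satisfies
\begin{equation}\label{count}
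n\leq n'+C_D\II .
\end{equation}
For remote $z$, the discs $\Omega_z=D_{d_z/2}(z)$ are disjoint, and on $\Omega_z$ we have $\Phi-\varphi_z+M\leq Ce^{-D/8}$. By Lemma \ref{approx}, these discs do not meet $N_\tau$ if $D$ is large and $\la$ is close to $1$.

Let $T_z$ be the annulus $d_z/2-K<|x-z|<d_z/2$. On each of its circles $\rho>1/2$ and $u$ has winding number one. Apply Lemma \ref{cap} on such a circle. The resulting configuration has $\int q\geq I_1(\la)-\pi=e_\la$, and $q$ is at most twice the energy density. Averaging over the circles, and using \eqref{id2} and Lemma \ref{approx}, we get
\begin{equation}\label{disc}
\int_{\Omega_z}q\geq e_\la-\frac CK\int_{T_z}\Big(\Pi+M^2+\sum_{z'}\varphi_{z'}^2\Big).
\end{equation}
We sum over the remote zeros. The terms with $\Pi$ and $M^2$ give at most $C\II/K$. Every point of the annuli is at distance at least $\frac12\max(d_{z'},D)-K$ from $z'$. So the last term gives at most
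\[
C_K\sum_{z'\in Z}e^{-\max(d_{z'},D)} .
\]
The zeros $z'$ whose nearest neighbor belongs to $Y$ contribute at most $Ce^{-D/2}\#Y$ to this sum. If the nearest neighbor is a point $z''\in Z$, Lemma \ref{corridor} gives
\[
e^{-\max(d_{z'},D)}\leq D^{-1/2}d_{z'}^{1/2}e^{-d_{z'}}\leq CD^{-1/2}\int_{\R^2}\varphi_{z'}\varphi_{z''} .
\]
Thus the sum is at most $CD^{-1/2}\II$. Since $q\geq\tau^2/2$ on $N_\tau$, from \eqref{budget}, \eqref{count} and \eqref{disc} we conclude that
\[
\frac{\tau^2}2|N_\tau|\leq\Big(\frac CK+\frac{C_K}{\sqrt D}+C_De_\la\Big)\II .
\]
We choose $K$ large, then $D$ large, and finally $\la$ close to $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mag}]
Fix $L\geq R+1$ so large that the coefficient $Ce^{-L/R}$ in Lemma \ref{far} is at most $c_*/8$. The function $1-\omega$ is supported in a set of measure at most $\pi L^2\#Y$. It is at least $1/2$ on the disjoint discs $D_{1/2}(y)$, $y\in Y$, and at most $4|N_\tau|/\pi$ of these discs are contained in $N_\tau$. Apply Lemma \ref{near} with $2\pi L^2\ve=c_*/8$, which fixes $\tau$. Since $G$ is bounded, we obtain
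\[
\int(1-\omega)\widetilde G\geq\Big(\frac{c_*}2-\frac{c_*}8\Big)\#Y-C|N_\tau| .
\]
We add the estimate of Lemma \ref{far} and use $\omega\geq e^{-L/R}$. This gives
\[
\int B^2-n\int_{\R^2}B_\la^2=\int\widetilde G\geq c\,\II-C|N_\tau| .
\]
By Lemma \ref{defect}, the last term is absorbed when $\la$ is close to $1$.
\end{proof}

\section{Variational Analysis: the type II case}
Now we can prove Theorem \ref{main}. To obtain the lower bound we work on large tori, where minimizers exist, and integrate Proposition \ref{mag} with respect to $\la$. To exclude minimizers we apply the same proposition on the plane.

Both steps use the following scaling. If $t=\sqrt{\mu/\la}$ and $(u^t,A^t)(x)=(u(tx),tA(tx))$, then
\begin{equation}\label{scale}
E_\mu[u^t,A^t]=E_\la[u,A]+\frac12\Big(\frac\mu\la-1\Big)\int B^2 .
\end{equation}
Thus $\EE$ is an infimum of affine functions, hence concave, and $2\la\EE'(\la)=\int B_\la^2$ wherever it is differentiable.

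\begin{proof}[Proof of Theorem \ref{main}]
The case $n=0$ is trivial, and $(u,A)\mapsto(\bar u,-A)$ reverses the degree. So let $n\geq1$, and let $\la_0$ be given by Proposition \ref{mag}. We carry out the first part of the argument for $n=1$, and then for $n\geq2$. In the second case the hypothesis $I_1=\EE$ is therefore available on $[1,\la_0]$.

For large $\ell$, let $F(\la)$ be the minimum of $E_\la$ in degree $n$ on the square torus of side $\ell/\sqrt\la$. By the direct method in the Coulomb gauge, it is attained by a smooth solution. By \eqref{scale}, $F$ is concave, and at each point of differentiability $2\la F'(\la)=\int B^2$ for every minimizer.

Suppose that $F(\la)<n\EE(\la)$ for some $\la\in[1,\la_0]$. Configurations with $u\equiv0$ have energy at least $\ell^2/8$, so the minimizer is admissible. By Proposition \ref{mag}, $F'\geq n\EE'$ at almost every such $\la$. On the other hand $F(1)\geq\pi n=n\EE(1)$ by \eqref{bog}. Both functions are Lipschitz on $[1,\la_0]$, so $F\geq n\EE$ on this interval.

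A planar configuration whose energy density has compact support can be transplanted to any sufficiently large torus. By the approximation described after Lemma \ref{cap}, we get $I_n(\la)\geq n\EE(\la)$. Equality follows from \eqref{upper}.

Finally, let $1<\la\leq\la_0$ and let $(u,A)$ be a planar minimizer of degree $n$. In a suitable gauge it is an admissible solution. Let $1<\mu<\la$. We apply \eqref{scale} to $(u,A)$, and also to the radial vortex with coupling $\mu$. This gives
\[
n\EE(\mu)\leq n\EE(\la)-\frac{\la-\mu}{2\la}\int B^2,\qquad\EE(\la)\leq\EE(\mu)+\frac{\la-\mu}{2\mu}\int B_\mu^2 .
\]
Hence $\int B^2\leq n\frac\la\mu\int B_\mu^2$. By Lemma \ref{compact} and \eqref{tails}, along a sequence $\mu\uparrow\la$ the radial vortices converge to a radial vortex with coupling $\la$. For this vortex,
\[
\int B^2\leq n\int B_\la^2 .
\]
Proposition \ref{mag} then gives $\II=0$. By the observation at the end of Section 4, $n=1$ and $(u,A)$ is this radial vortex, up to translation and gauge.
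\end{proof}

\appendix
\section{The radial vortex}
The decay of the radial vortex at fixed $\la$ is classical \cite{Pl,JT}. We need it uniformly as $\la\to1$.

\begin{lem}\label{radial}
As $\la\downarrow1$ one has $\EE(\la)\to\pi$ and $\beta_\la\to\beta$, and the radial vortex converges in $C^\infty_{loc}$ to the self-dual one. Moreover, \eqref{tails} holds uniformly for $\la$ close to $1$.
\end{lem}
\begin{proof}
Using the self-dual vortex as a trial function, we get
\[
\pi\leq\EE(\la)\leq\pi+\pi\beta(\la-1).
\]
By Lemma \ref{compact} and \eqref{bog}, every limit is a self-dual configuration of finite energy with the same symmetry. So it is the self-dual radial vortex. Since $f_\la$ is increasing, there is $r_1\geq3$ such that $f_\la^2\geq9/10$ for $r\geq r_1$ and all $\la$ close to $1$.

The functions $h_\la=1-a_\la$ and $g_\la=1-f_\la$ satisfy
\[
h_\la''-\frac{h_\la'}r=f_\la^2h_\la,\qquad-\Delta g_\la+\frac\la2f_\la(1+f_\la)g_\la=\frac{f_\la h_\la^2}{r^2},\qquad B_\la'=-\frac{f_\la^2h_\la}r .
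\]
Comparison on $r\geq r_1$ gives $h_\la\leq Ce^{-3r/4}$, and then $g_\la+|B_\la|\leq Ce^{-3r/4}$. Consequently $-\Delta g_\la+g_\la\leq Ce^{-3r/2}$. A second comparison, with $C_1K_0(r)-C_2e^{-3r/2}$, yields $g_\la\leq C\varphi$. The equation then gives $|g_\la'|\leq C\varphi$. Here $K_0$ and $I_0$ denote the modified Bessel functions.

By \eqref{id1}, the function $S_\la=(-\Delta+1)B_\la=2w_\la B_\la+2f_\la f_\la'h_\la/r$ is $O(e^{-3r/2})$. The radial Green formula gives, for $r\geq1$,
\[
B_\la=c_\la K_0+O(e^{-3r/2}),\qquad c_\la=\int_0^\infty I_0S_\la\,r\,dr,
\]
and the corresponding formula for $B_\la'$. By dominated convergence $c_\la\to c_1$, and $c_1>0$ because $S_1>0$. This proves \eqref{tails} for large $r$. On bounded sets it follows from $B_\la\to W>0$. Finally, $\beta_\la\to\beta$ by dominated convergence.
\end{proof}

\section{A useful estimate}
\begin{lem}\label{corridor}
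If $d=|z-z'|$ and $2\leq\ell\leq d/2$, then
\[
\int_{D_\ell(z)}\varphi_z\varphi_{z'}\geq c\,\ell\,\varphi(d).
\]
In particular, $\int_{\R^2}\varphi_z\varphi_{z'}\geq c\,d^{1/2}e^{-d}$ for $d\geq4$.
\end{lem}
\begin{proof}
Take $z=0$ and $z'=(d,0)$, and consider the set
\[
\ell/4\leq x_1\leq\ell/2,\qquad|x_2|\leq\sqrt{x_1}/2 .
\]
It is contained in $D_\ell(0)$ and has area at least $c\,\ell^{3/2}$. On it $|x|+|x-z'|\leq d+1/4$, so that $\varphi_z\varphi_{z'}\geq c\,\ell^{-1/2}\varphi(d)$.
\end{proof}

\end{document}
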